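# Exact-repair MDS codes for all parameters: short codes and a lower bound of the same order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suh and Ramchandran showed that $(n,k)$ MDS codes with exact repair from any $d$ helpers approach the cut-set bound as the number $\ell$ of subsymbols per node tends to infinity. We determine the least $\ell$ at which the bound is attained, up to an absolute constant factor in the exponent. With $s=d-k+1$ and $m=\lceil (k-1)/s\rceil$, it lies between $s^{m/2}$ and $\binom{ms}{m}$, for every length $n$. The upper bound comes from an explicit elliptic-curve construction over every field with at least $16(n+s-1)$ elements. It proves the existence conjecture of Duursma and Wang. The lower bound removes the $\log s$ gap in the exponent left by Alrabiah and Guruswami. For $d=k+1$, a spinor construction lowers $\ell$ further, to $2^{\lfloor k/2\rfloor}$ for every $n$.

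## 1. Introduction

Throughout, $2\le k<d<n$ and
$$s=d-k+1,\qquad m=\left\lceil \frac{k-1}{s}\right\rceil .$$
The omitted cases $k=1$ and $d=k$ are handled by replication and by Reed–Solomon codes.

An *$(n,k,d)$ MSR code with sub-packetization $\ell$* over a field $\mathbb F$ is a linear subspace of $(\mathbb F^\ell)^n$ of dimension $k\ell$. Its $n$ blocks are called nodes, and they must have two properties.

* **MDS.** Any $k$ nodes determine the codeword.
* **Exact repair.** For any node and any set of $d$ other nodes (the helpers), each helper can send $\ell/s$ linear combinations of its symbols so that these messages determine the given node.

The download $d\ell/s$ equals the cut-set bound [6]. Let $\ell^*(n,k,d)$ be the least possible $\ell$ over all fields.

Suh and Ramchandran [13] (see also [4]) proved that the cut-set bound is approached for all $(n,k,d)$, provided $\ell$ and the field are sufficiently large. We ask how large they must be.

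### Best previous results

*Constructions in which $\ell$ grows with $n$.* Ye and Barg [18] gave explicit codes for all parameters with $\ell=s^n$. The best general bound of this kind is $\ell=s^{\lceil n/(s+1)\rceil}$, due to Li, Wang, Hu and Ye [10], over fields of size about $ns+s2^{s-1}$. The case $d=k+1$, with $\ell=2^{\lceil n/3\rceil}$, is in [16].

*Constructions in which $\ell$ is independent of $n$.* For all parameters, cascade codes [9] and their multilinear form [8] give $\ell=s^k$. For $m=1$, product-matrix codes [12] give $\ell=s$.

Duursma and Wang [7] conjectured that codes with $\ell=\binom{ms}{m}$ always exist over sufficiently large fields, and verified finitely many pairs $(m,s)$ by computer. In November 2026, Wang, Ma, Li, Zhang, Li and Luo [15] proved the cases $m=2,3$, and $(m,s)=(4,2),(5,2)$, in every characteristic. For $m=2,3$ and $d=(m+1)s$, their field sizes are $O(n^2)$ and $O(n^4)$ when $n=d+1$, and grow as $n^{d-1}$ when $d$ is fixed. They leave open both general $m$ and closed-form constructions over fields of polynomial size.

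*Lower bounds.* Alrabiah and Guruswami [1] proved
$$\ell\ \ge\ \Big(\frac{s^2}{s^2-s+1}\Big)^{(k-1)/2}=\exp\big(\Theta(k/s)\big). \tag{1}$$
They state this for $d=n-1$, and the general case follows by puncturing. They leave open whether the base of the exponential can be raised to $s$. Bounds of the form $s^{\Omega(k/s)}$ were known under additional restrictions, such as optimal access [3, 14].

### New results

**Theorem 1.** For all $2\le k<d<n$ and every prime power $q\ge 16(n+s-1)$, there is an explicit $(n,k,d)$ MSR code over $\mathbb F_q$ with $\ell=\binom{ms}{m}$.

**Theorem 2.** For all $k\ge2$, $n\ge k+2$ and every prime power $q\ge n+2$, there is an explicit $(n,k,k+1)$ MSR code over $\mathbb F_{q^3}$ with $\ell=2^{\lfloor k/2\rfloor}$.

**Theorem 3.** Every $(n,k,d)$ MSR code, over any field, has $\ell\ge s^{m/2}$.

Since $\binom{ms}{m}<(es)^m$, Theorems 1 and 3 give the following.

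**Corollary 4.** For all $2\le k<d<n$,
$$\tfrac12\, m\ln s\ \le\ \ln \ell^*(n,k,d)\ \le\ m(\ln s+1).$$
Thus $\ell^*=s^{\Theta(m)}$, with absolute constants.

Theorem 1 proves the existence conjecture of [7] for all parameters, in every characteristic, over fields of linear size. It lowers the best general length-independent bound from $s^k$ to less than $(es)^{\lceil (k-1)/s\rceil}$. Its $\ell$ is smaller than that of [10] whenever $\lceil n/(s+1)\rceil\ge m(1+1/\ln s)$. For small $s$ and rate close to 1, the codes of [10] remain smaller.

Theorem 2 improves exponentially on the conjectured value, from $\binom{2m}{m}$ to $2^m$. For $k=9$ and $k=11$ it gives $\ell=16$ and $32$, against $70$ and $252$ in [15]. It beats $2^{\lceil n/3\rceil}$ whenever $n>3\lfloor k/2\rfloor$.

Theorem 3 is stronger than (1) for all $k$ and $s$. Indeed $\sqrt2>4/3$, and for $s\ge3$ we have $s^{1/s}>1+1/s>s^2/(s^2-s+1)$. For $d=n-1$ and fixed rate $R=k/n$, it gives $\ell=\Omega_R\big(n^{R/(2(1-R))}\big)$. In that regime (1) is a constant, and the divisibility $s\mid\ell$ gives only $\Omega(n)$.

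### Shortening

We use one standard reduction [12]. Given an $(n+\delta,k+\delta,d+\delta)$ MSR code, keep the codewords that vanish on $\delta$ fixed nodes and delete those nodes. The result has dimension $k\ell$. The deleted nodes are known to be zero, so they can be added at no cost to any decoding set or helper set. We obtain an $(n,k,d)$ MSR code with the same $\ell$, $s$ and field.

## 2. Codes from elliptic curves: proof of Theorem 1

By shortening with $\delta=ms+1-k\le s-1$, we may assume
$$k=ms+1,\qquad d=(m+1)s,\qquad q\ge16n .$$
Then $n\ge d+1\ge 2m+3$. Put $h=m(s-1)$.

The file will be a vector-valued form, and each node will store one coordinate of it on one hyperplane. This layout is modelled on [7, 12], and the MDS argument uses the interpolation formula of Chung and Yao [5]. The new ingredient is to take both the coordinates and the hyperplanes from an elliptic curve. Repair then reduces to one inequation in the group of the curve.

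### 2.1 Standard facts

Let $E$ be an elliptic curve with origin $O$, and write $[a]$ for the divisor of a point $a$. For a line bundle $N\cong\mathcal O(\sum n_i[a_i])$, the point $\sigma(N)=\sum n_ia_i\in E$ depends only on $N$ and is additive in $N$.

**(E1)** If $\deg N>0$, then $\dim H^0(N)=\deg N$. If $\deg N=0$ and $\sigma(N)\ne O$, then $H^0(N)=0$.

**(E2)** Over an algebraically closed field, let $\pi(u)=z-mu$ with $z\in E$. Then
$$\deg\pi^*N=m^2\deg N,\qquad \sigma(\pi^*N)=m\big((\deg N)z-\sigma(N)\big).$$
To see this, recall that the pullback of the symmetric divisor $[O]$ under multiplication by $m$ is linearly equivalent to $m^2[O]$ [11, §6]. The divisor $\pi^*[a]$ is the translate of this pullback by a point $u_0$ with $mu_0=z-a$. It therefore has degree $m^2$ and sum $m^2u_0=m(z-a)$. Extend additively. This holds in every characteristic.

**(E3)** (Seesaw theorem [11, §5].) Over an algebraically closed field, suppose a line bundle on $E\times E$ restricts to $N$ on every fibre $\{u\}\times E$. Then it is isomorphic to $A\boxtimes N$ for some line bundle $A$ on $E$. Its space of sections is $H^0(A)\otimes H^0(N)$.

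**(E4)** (Waterhouse [17, Theorem 4.1].) If $\gcd(t,q)=1$ and $t^2\le4q$, then some elliptic curve over $\mathbb F_q$ has exactly $q+1-t$ rational points.

### 2.2 The curve and the nodes

**Lemma 5.** There are an elliptic curve $E/\mathbb F_q$, an odd prime $p$, and a surjective homomorphism $\chi:E(\mathbb F_q)\to\mathbb Z/p$ such that $|\ker\chi|\ge n+1$ and $\chi(x)=0$ whenever $mx=O$.

*Proof.* For at least one $p\in\{3,5,7,11\}$, the exact power $p^\nu$ dividing $m$ is at most $m^{1/4}$. Put $P=p^{2\nu+1}\le 11\sqrt m$.

Two integers $t\in[-P,P)$ satisfy $t\equiv q+1\pmod P$, and at least one of them is prime to $q$. If $p\mid q$, this is because both are $1$ modulo $p$. Otherwise it is because their difference $P$ is prime to the characteristic. For this $t$ we have $t^2\le121m\le4q$. By (E4), there is a curve whose group $\Gamma=E(\mathbb F_q)$ has order $q+1-t$, a multiple of $P$.

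The kernel of multiplication by $m$ on $\Gamma$ has order dividing $m^2$. Hence $p$ divides $|m\Gamma|$, and there is a surjective homomorphism $\psi:m\Gamma\to\mathbb Z/p$. Set $\chi(x)=\psi(mx)$. Finally,
$$|\ker\chi|\ \ge\ \frac{16n-11\sqrt m}{11}\ \ge\ n+\frac{10m+15}{11}-\sqrt m\ \ge\ n+1.\qquad\blacksquare$$

Such a pair $(E,\chi)$ can be found by exhaustive search in time polynomial in $q$.

Choose $\eta,\mu\in E(\mathbb F_q)$ with $\chi(\eta)=1$ and $\chi(\mu)\notin\{0,1-s\}$. This is possible because $p\ge3$. Thus
$$\chi(\eta)\neq0,\qquad\chi(\mu)\ne0,\qquad\chi\big(\mu+(s-1)\eta\big)\neq0. \tag{2}$$
Index the nodes by any $n$ distinct points of $\ker\chi$ other than $\eta-\mu$.

### 2.3 The code

Let
$$L=\mathcal O\big((m+1)[O]+[\eta]\big),\qquad M=\mathcal O\big(m[O]+[\mu]\big).$$
Put $U=H^0(L)$ and $X=H^0(M)$, of dimensions $m+2$ and $m+1$.

For a node $a$, fix bases of the fibres of $L$ and $M$ at $a$. Let $\lambda_a\in U^*$ and $\xi_a\in X^*$ be the evaluations at $a$, and put $U_a=\ker\lambda_a$. By (E1), $\dim U_a=m+1$, and $\dim (U_a\cap U_b)=m$ for $a\ne b$. Forms and their restrictions below are formal polynomials.

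* **File.** A file is an element $F\in\operatorname{Sym}^h(U^*)\otimes X$, that is, an $X$-valued form of degree $h$ on $U$. Write $F_a=\xi_a\circ F$.
* **Storage.** Node $a$ stores the restriction of $F_a$ to $U_a$.
* **Help.** To repair node $b$, helper $a$ sends the restriction of its form to $U_a\cap U_b$.

Since $h+m=ms=k-1$, a node stores $\binom{h+m}{m}=\binom{ms}{m}=\ell$ symbols. A helper sends $\binom{ms-1}{m-1}=\ell/s$ symbols. The file has $(m+1)\binom{k}{m+1}=k\ell$ symbols.

All maps are linear. It therefore remains to show that $k$ zero nodes force $F=0$, and that $d$ zero messages force the failed node to be zero.

### 2.4 The MDS property

Suppose all nodes in a $k$-set $K$ store zero.

For each $I\subseteq K$ of size $m+1$, (E1) gives a nonzero $g_I\in U$ vanishing on $I$. Its remaining zero is $\eta-\sum_{a\in I}a$, which is not a node because $\chi(\eta)\ne0$. So for $a\in K$,
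$$\lambda_a(g_I)=0\iff a\in I. \tag{3}$$

For $a\in I$ we have $g_I\in U_a$, so $F_a(g_I)=0$. Hence $F(g_I)\in X$ vanishes on $I$, and it is a section of $M(-\sum_{a\in I}[a])$. This bundle has degree $0$, and its sum is nonzero because $\chi(\mu)\ne0$. Thus $F(g_I)=0$ for every $I$.

The form $\prod_{a\in K\setminus I}\lambda_a$ has degree $k-m-1=h$. By (3), it is nonzero at $g_I$ and zero at every other $g_J$. There are $\binom k{m+1}=\dim\operatorname{Sym}^h(U^*)$ such forms, so they are a basis. Consequently a form of degree $h$ that vanishes at all $g_I$ is zero. Hence $F=0$.

### 2.5 Repair

Fix a failed node $b$ and a set $D$ of $d$ helpers, and suppose all their messages are zero. We prove that $F|_{U_b}=0$, which implies that node $b$ stores zero. We may extend scalars to $\overline{\mathbb F}_q$.

Identify $U_b$ with $H^0(L_b)$, where $L_b=L(-[b])$ has degree $m+1$ and sum $\eta-b$. For $a\ne b$, the restriction $\lambda_a|_{U_b}$ is evaluation of sections of $L_b$ at $a$, up to a nonzero scalar. The hypothesis says that
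$$\lambda_a|_{U_b}\ \text{ divides }\ F_a|_{U_b}\qquad\text{for all }a\in D. \tag{4}$$

**Lemma 6.** If a nonzero $g\in H^0(L_b)$ vanishes at a point $z_0$, then $F(g)\in H^0(M)$ also vanishes at $z_0$.

The proof pulls back by multiplication by $m$, a device suggested by the theory of vector bundles on elliptic curves [2]. No result of that theory is needed.

*Proof.* Write the divisor of $g$ as $[z_0]+\dots+[z_m]$, so that $\sum_j z_j=\eta-b$.

*Step 1: move $g$ in a family.* Put $\pi(u)=z_0-mu$. Let $\Delta$ be the divisor on $E\times E$ obtained by adding the graphs of $\pi$ and of the $m$ translations $u\mapsto z_j+u$, $1\le j\le m$. Its restriction to $\{u\}\times E$ is
$$[z_0-mu]+[z_1+u]+\dots+[z_m+u].$$
This divisor has degree $m+1$ and sum $\eta-b$, so it belongs to the class of $L_b$.

By (E3), $\mathcal O(\Delta)\cong A\boxtimes L_b$ for some $A$, and the section defining $\Delta$ is an element $G\in H^0(A)\otimes U_b$. In a local trivialization of $A$, we view $G$ as a regular function with values in $U_b$. Its value $G(O)$ is a nonzero multiple of $g$.

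Restricting $\Delta$ to $E\times\{O\}$ gives $A\cong\mathcal O\big(\pi^*[O]+\sum_{j=1}^m[-z_j]\big)$. By (E2),
$$\deg A=m(m+1),\qquad \sigma(A)=(m+1)z_0-(\eta-b). \tag{5}$$

*Step 2: build a section with many zeros.* Since $F$ is homogeneous of degree $h$, we have $F(G)\in H^0(A^h)\otimes H^0(M)$. Pulling back along $u\mapsto(u,\pi(u))$ gives
$$\Theta\in H^0(A^h\otimes\pi^*M),\qquad \Theta(u)=F(G(u))\big(\pi(u)\big).$$

Let $a\in D$, and let $Z_a$ be the scheme-theoretic fibre $\pi^{-1}(a)$. The scheme $Z_a\times\{a\}$ lies in the graph of $\pi$, and hence in $\Delta$. So $\lambda_a(G)$ vanishes on $Z_a$. On $Z_a$ the map $\pi$ factors through the point $a$, so $\Theta|_{Z_a}$ is identified with $F_a(G)|_{Z_a}$. This is zero by (4).

The $Z_a$ are pairwise disjoint. Therefore $\Theta$ is a section of
$$N=A^h\otimes\pi^*M',\qquad\text{where } M'=M\Big(-\sum_{a\in D}[a]\Big).$$

*Step 3: compute $N$.* We have $\deg M'=m+1-d=-(m+1)(s-1)$ and $h=m(s-1)$. By (5) and (E2),
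$$\deg N=m(s-1)\cdot m(m+1)-m^2(m+1)(s-1)=0,$$
and
$$\begin{aligned}\sigma(N)&=m(s-1)\big((m+1)z_0-(\eta-b)\big)+m\Big(-(m+1)(s-1)z_0-\mu+\sum_{a\in D}a\Big)\\&=m\Big(\sum_{a\in D}a+(s-1)b-\mu-(s-1)\eta\Big).\end{aligned}$$

The point in the last parentheses is $\mathbb F_q$-rational, and $\chi$ is nonzero on it by (2). By Lemma 5 it is not killed by $m$. Thus $\sigma(N)\ne O$, and (E1) gives $\Theta=0$. Evaluating at $u=O$ gives $F(g)(z_0)=0$. $\blacksquare$

Now let $g\in H^0(L_b)$ have $m+1$ distinct zeros. By Lemma 6, $F(g)$ vanishes at all of them, so it is a section of a bundle isomorphic to $M\otimes L_b^{-1}$. This bundle has degree $0$ and sum $\mu-\eta+b$, which is nonzero by the choice of nodes. Hence $F(g)=0$.

Such $g$ form a Zariski-open subset of $U_b$. This subset is nonempty: fix distinct $z_2,\dots,z_m$, put $z_0=\eta-b-\sum_{j\ge1}z_j$, and note that all but finitely many $z_1$ make the $m+1$ points distinct. Therefore $F|_{U_b}=0$. This proves Theorem 1. $\blacksquare$

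## 3. Codes from spinors: proof of Theorem 2

Here $s=2$ and $m=\lfloor k/2\rfloor$. If $m=1$, Theorem 1 applies, because $q^3\ge16(n+1)$. So assume $m\ge2$. By shortening at most once, we may assume $k=2m+1$ and $n\le q-1$. Let $\mathbb F=\mathbb F_{q^3}$.

### 3.1 Clifford operators and weights

We use the classical spin representation. Let $\Lambda$ be the exterior algebra over $\mathbb F$ on generators $e_0,\dots,e_m$. Its even part $\Lambda^+$ and odd part $\Lambda^-$ each have dimension $\ell=2^m$.

For $0\le i\le m$, let $\gamma_i$ be left multiplication by $e_i$, and let $\gamma_{k-i}$ be contraction with the dual vector $e_i^*$. For $x=(x_0,\dots,x_k)\in\mathbb F^{k+1}$, put
$$\gamma(x)=\sum_{i=0}^kx_i\gamma_i,\qquad Q(x)=\sum_{i=0}^mx_ix_{k-i},\qquad B(x,y)=\sum_{i=0}^kx_iy_{k-i}.$$
The operator $\gamma(x)$ reverses parity, and $B$ is the nondegenerate polar form of $Q$. In every characteristic,
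$$\gamma(x)^2=Q(x)\,\mathrm{Id},\qquad\gamma(x)\gamma(y)+\gamma(y)\gamma(x)=B(x,y)\,\mathrm{Id}. \tag{6}$$

**Lemma 7.** If $Q(v)=0$, then $\dim\gamma(v)\Lambda^+\le\ell/2$.

*Proof.* Since $\gamma(v)^2=0$, its rank on $\Lambda$ is at most $\ell$. This rank is the sum of its ranks on $\Lambda^+$ and on $\Lambda^-$.

The space $v^\perp$ has dimension at least $2m+1$, more than half of $2m+2$. So $B$, and hence $Q$, is not identically zero on it. Take $u\in v^\perp$ with $Q(u)\ne0$. Then $\gamma(u)$ is invertible, reverses parity and anticommutes with $\gamma(v)$. The two ranks are therefore equal. $\blacksquare$

Choose $\theta\in\mathbb F\setminus\mathbb F_q$, which has degree 3 over $\mathbb F_q$. Choose $w_2,\dots,w_m\in\mathbb F_q^*$ with $c=\sum_{i=2}^mw_i^{-1}\ne0$. This is possible since $q\ge3$. Put
$$w_0=-\frac1{\theta+c},\qquad w_1=\frac1\theta,\qquad w_{m+1}=\dots=w_k=1.$$
Then
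$$\sum_{i=0}^mw_i^{-1}=0,\qquad w_0\notin\operatorname{span}_{\mathbb F_q}(w_1,\dots,w_m). \tag{7}$$

The first assertion is immediate. For the second, suppose $1/(\theta+c)=\alpha/\theta+\beta$ with $\alpha,\beta\in\mathbb F_q$. Then $\theta=\alpha(\theta+c)+\beta\theta(\theta+c)$. Comparing coefficients of $\theta^2$, $\theta$ and $1$ gives $\beta=0$, $\alpha=1$ and $c=0$, a contradiction.

### 3.2 The code

A file is a polynomial $C(z)=\sum_{i=0}^kC_iz^i$, with coefficients $C_i\in\Lambda^+$, that satisfies
$$\sum_{i=0}^kw_i\gamma_iC_i=0. \tag{8}$$
This is one equation in $\Lambda^-$, so the files form a space of dimension at least $(k+1)\ell-\ell=k\ell$. Index the nodes by distinct elements $a\in\mathbb F_q^*$. Node $a$ stores $C(a)\in\Lambda^+$.

**MDS.** Suppose $C$ vanishes on a set $K$ of $k$ nodes. Then $C(z)=f(z)\psi$, where $\psi\in\Lambda^+$ and
$$f(z)=\prod_{a\in K}(z-a)=\sum_i f_iz^i\in\mathbb F_q[z].$$
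Equation (8) says that $\gamma(x)\psi=0$, where $x_i=w_if_i$. Now
$$Q(x)=\sum_{i=0}^mw_if_if_{k-i}\ne0$$
by (7), because $f_0f_k\ne0$. By (6), $\gamma(x)$ is invertible, so $\psi=0$. Thus any $k$ nodes determine the file, and the file space has dimension exactly $k\ell$.

**Repair.** For a failed node $b$, define $v\in\mathbb F^{k+1}$ by $v_{k-i}=b^i/w_i$ for $0\le i\le k$. By (7),
$$Q(v)=b^k\sum_{i=0}^m w_i^{-1}=0.$$
Helper $a$ sends $\gamma(v)C(a)$, which takes at most $\ell/2$ symbols by Lemma 7.

Any $k+1$ such messages determine the polynomial $\gamma(v)C(z)$ by interpolation, and hence determine every $\gamma(v)C_i$. Apply $\gamma(v)$ to (8) and use $\gamma(v)\gamma_i=v_{k-i}\,\mathrm{Id}-\gamma_i\gamma(v)$. This gives
$$C(b)=\sum_{i=0}^kb^iC_i=\sum_{i=0}^kw_i\,\gamma_i\big(\gamma(v)C_i\big).$$
The right-hand side is known, so node $b$ is recovered. This proves Theorem 2. $\blacksquare$

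## 4. The lower bound: proof of Theorem 3

### 4.1 Reduction to subspaces

The following reduction is due to Tamo, Wang and Bruck [14]. We include a proof for completeness.

**Lemma 8.** Given an $(n,k,d)$ MSR code, there are subspaces $H_1,\dots,H_{k-1}$ of $V=\mathbb F^\ell$, each of dimension $\ell/s$, and invertible linear maps $\Phi_{i,t}$ on $V$, for $1\le i\le k-1$ and $1\le t\le s$, such that
$$\Phi_{j,t}H_i=H_i\quad(j\ne i),\qquad\qquad V=\bigoplus_{t=1}^s\Phi_{i,t}H_i. \tag{9}$$

*Proof.* Keep only $d+1=k+s$ nodes. Write them as column vectors $c_1,\dots,c_k$ and $c_{k+t}=\sum_{j=1}^k C_{t,j}c_j$ for $1\le t\le s$. The MDS property makes every $C_{t,j}$ invertible.

Consider the repair of node $i\le k-1$ from the other $d$ nodes. Let $S_{i,t}$ be the space of row vectors applied by node $k+t$, so $\dim S_{i,t}\le\ell/s$. Repair must succeed on files supported on $c_i$. Hence
$$\bigoplus_{t=1}^sS_{i,t}C_{t,i}=\mathbb F^\ell ,$$
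and each $S_{i,t}$ has dimension exactly $\ell/s$. In particular, the map from $c_i$ to the $s$ parity messages is bijective.

Now fix $j\le k$ with $j\ne i$. Take any $c_j$ on which helper $j$ sends zero, set the other data nodes except $c_i$ to zero, and choose $c_i$ so that all parity messages vanish. All messages are then zero, so $c_i=0$. It follows that $S_{i,t}C_{t,j}$ annihilates $c_j$.

Thus each $S_{i,t}C_{t,j}$ lies in the row space used by helper $j$, which has dimension at most $\ell/s$. So $S_{i,t}C_{t,j}$ does not depend on $t$.

Let $V$ be the space of row vectors, and put
$$H_i=S_{i,t}C_{t,k},\qquad \Phi_{j,t}(x)=x\,C_{t,k}^{-1}C_{t,j}C_{1,j}^{-1}C_{1,k}.$$
Then $\Phi_{j,t}H_i=S_{i,t}C_{t,j}C_{1,j}^{-1}C_{1,k}$, and both parts of (9) follow. $\blacksquare$

### 4.2 A restriction inequality

Following [1], consider the algebras
$$\mathcal A_i=\{T\in\operatorname{End}V:\ TH_j\subseteq H_j\text{ for all }j\le i\},\qquad0\le i\le k-1.$$
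Alrabiah and Guruswami track $\dim\mathcal A_i$. We instead track the restrictions of $\mathcal A_i$ to a filtration of $V$ that changes with $i$.

For a subspace $W\subseteq V$, put
$$\mathcal A_i|_W=\{T|_W:T\in\mathcal A_i\}\subseteq\operatorname{Hom}(W,V),\qquad\rho_i(W)=\dim\mathcal A_i|_W .$$

**Lemma 9.** Let $i\ge1$, $H=H_i$, and $W\subseteq W'\subseteq V$. Then
$$\rho_i\big(W+(H\cap W')\big)\ \le\ \rho_{i-1}(W)-\rho_{i-1}(H\cap W)+\frac1s\,\rho_{i-1}(H\cap W').$$

*Proof.* Put $Y=H\cap W'$. The algebra $\mathcal A_{i-1}$ contains $\mathcal A_i$ and every $\Phi_{i,t}$. So there is a linear map
$$(\mathcal A_i|_Y)^s\longrightarrow\mathcal A_{i-1}|_Y,\qquad(T_1,\dots,T_s)\longmapsto\sum_t\Phi_{i,t}T_t .$$
Each $T_t$ maps $Y$ into $H$, so the direct sum in (9) shows that this map is injective. Hence
$$\rho_i(Y)\le\rho_{i-1}(Y)/s.$$

Next consider the restriction map from $\mathcal A_i|_{W+Y}$ onto $\mathcal A_i|_Y$. An element of its kernel is determined by its restriction to $W$. That restriction lies in $\mathcal A_{i-1}|_W$ and vanishes on $H\cap W\subseteq Y$. The kernel therefore has dimension at most $\rho_{i-1}(W)-\rho_{i-1}(H\cap W)$. Adding the two bounds proves the lemma. $\blacksquare$

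### 4.3 A moving filtration

Define subspaces $W_{i,j}$, for $0\le i\le k-1$ and $j\in\mathbb Z$, by
$$W_{0,j}=\begin{cases}V&j\le0,\\0&j\ge1,\end{cases}\qquad\qquad W_{i,j}=W_{i-1,j}+(H_i\cap W_{i-1,j-1}).$$
By induction on $i$, we have $W_{i,j}\subseteq W_{i,j-1}$, with $W_{i,j}=V$ for $j\le0$ and $W_{i,j}=0$ for $j>i$.

*The filtration reaches depth $m$.* The dimension formula for a sum gives
$$\dim W_{i,j}-\dim W_{i-1,j}=\dim(H_i\cap W_{i-1,j-1})-\dim(H_i\cap W_{i-1,j}).$$
Summed over $j\ge1$, the right-hand side telescopes to $\dim H_i=\ell/s$. Summing also over $i$,
$$\sum_{j\ge1}\dim W_{k-1,j}=\frac{(k-1)\ell}{s}>(m-1)\ell .$$
Each term is at most $\ell$, and the terms are nonincreasing. Hence
$$W_{k-1,j}\ne0\qquad\text{for all }j\le m. \tag{10}$$

*A potential that does not increase.* Put
$$\Psi_i=\sum_{j\in\mathbb Z}s^j\rho_i(W_{i,j}).$$
This series and those below converge absolutely, because $0\le\rho_i\le\ell^2$ and the terms vanish for large $j$.

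Apply Lemma 9 with $W=W_{i-1,j}$ and $W'=W_{i-1,j-1}$, multiply by $s^j$, and sum over $j$:
$$\Psi_i\ \le\ \Psi_{i-1}-\sum_js^j\rho_{i-1}(H_i\cap W_{i-1,j})+\sum_js^{j-1}\rho_{i-1}(H_i\cap W_{i-1,j-1}).$$
The last two sums are equal. So $\Psi_i\le\Psi_{i-1}$.

*Conclusion.* We have $\rho_0(V)=\ell^2$. Since $\mathcal A_{k-1}$ contains the identity, (10) gives $\rho_{k-1}(W_{k-1,j})\ge1$ for all $j\le m$. Therefore
$$s^m\sum_{j\le0}s^j=\sum_{j\le m}s^j\ \le\ \Psi_{k-1}\ \le\ \Psi_0=\ell^2\sum_{j\le0}s^j .$$
Hence $\ell^2\ge s^m$. This proves Theorem 3. $\blacksquare$

## 5. What remains open

For large $s$, the two exponents in Corollary 4 differ by a factor $2+o(1)$. In terms of the subspace families (9), Theorem 3 bounds their size by $2s\log_s\ell$. The sharp bound $(s+1)\log_s\ell+O(1)$ conjectured in [1] remains open.

Theorem 1 attains the parameters conjectured in [7] with a different choice of node subspaces. It does not decide whether the particular determinant studied in [7, 15] is always nonzero.
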